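\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Leb}{Leb}

\begin{document}
\title[Periodic points of prevalent surface diffeomorphisms]{Asymptotics of all periodic points of prevalent $C^\infty$ surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

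\begin{abstract}
We count the fixed points of $f^n$, with no restriction on their type or on their Lyapunov exponents, for a prevalent $C^\infty$ diffeomorphism $f$ of a closed surface and for a prevalent area-preserving one. Their growth rate is the topological entropy $h$, which answers a question of Bowen in the sense of prevalence. Sinks, sources and elliptic points have growth rate at most $h/2$. When $h>0$, the total count has the same leading term as for an Axiom A diffeomorphism, with an exponentially smaller error, and the Artin--Mazur zeta function extends meromorphically beyond its disk of convergence.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

The study of the number $P_n(f):=\#\Fix(f^n)$ for a general smooth map begins with Artin and Mazur \cite{AM}, who bounded the number of isolated fixed points of $f^n$ exponentially for a dense set of maps. For Axiom A diffeomorphisms, the zeta function
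$$\zeta_f(z):=\exp\sum_{n\ge1}\frac{P_n(f)}{n}z^n$$
is rational \cite{Manning}, and by \cite{Bo71}
\begin{equation}\label{Bowen}
\limsup_{n\to\infty}\frac1n\log^+P_n(f)=h_{\rm top}(f).
\end{equation}
Bowen \cite{Bo78} asked whether (\ref{Bowen}) holds for typical diffeomorphisms. In the sense of Baire category it does not: Kaloshin \cite{K00} showed that arbitrarily fast growth is generic in Newhouse domains. Arnold \cite[Problem 1992-13]{Ar} asked for an exponential bound at almost every parameter of a generic family. This fails too, for area-preserving surface diffeomorphisms \cite{As}, in finite smoothness \cite{Be21}, and for $C^\infty$ self-maps of surfaces \cite{Be26}. There remains the measure-theoretic notion of prevalence \cite{Ch,HSY}, for which the question of an exponential bound is Problem 1 of \cite{K00}. The best estimate in the literature, as far as we know, is that of Kaloshin and Hunt \cite{KH01,KH07}: for each $\delta>0$, a prevalent diffeomorphism satisfies $P_n(f)\le\exp(Cn^{1+\delta})$. It allows the left-hand side of (\ref{Bowen}) to be infinite. In this paper we prove (\ref{Bowen}), and find the exact asymptotics of $P_n(f)$ at positive entropy, for prevalent $C^\infty$ diffeomorphisms of surfaces.
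\medskip

Let $M$ be a closed connected surface. Throughout, $\cG$ is one of the Polish groups
$$\Diff^\infty(M),\qquad \Diff^\infty_\omega(M):=\{f\in\Diff^\infty(M): f^*\omega=\omega\},$$
where in the second case $M$ is oriented and $\omega$ is a smooth area form. A Borel set $S\subset\cG$ is {\em Haar null} if there is a Borel probability measure $\nu$ on $\cG$ with $\nu(\phi S\psi)=0$ for all $\phi,\psi\in\cG$ (see \cite{Ch,My}). A property is {\em prevalent} if it holds outside a Haar null set.

A periodic point $x$ has two Lyapunov exponents $\lambda^-(x)\le\lambda^+(x)$. For $\chi\ge0$ we call it a {\em $\chi$-saddle} if $\lambda^-(x)<-\chi$ and $\lambda^+(x)>\chi$. Periodic points whose exponents stay away from zero are well understood. For every $f\in\Diff^\infty(M)$ with $h:=h_{\rm top}(f)>0$, one knows the following.
\medskip

{\em
{\rm (I)} {\rm (Katok \cite{Ka})} The left-hand side of (\ref{Bowen}) is at least $h$.

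{\rm (II)} {\rm (Burguet \cite{Bu})} For $0<\chi<h$, the number of $\chi$-saddles in $\Fix(f^n)$ has upper exponential growth rate $h$.

{\rm (III)} {\rm (Liao and Tong \cite[Theorem 1.4]{LT})} Let $\ell_1,\dots,\ell_p$ be the periods of the homoclinic classes supporting the ergodic measures of maximal entropy, which are finite in number by \cite{BCS}. For $0<\chi<h$ there is $\eta>0$ such that
$$\#\{x\in\Fix(f^n):|\lambda^\pm(x)|>\chi\}=e^{nh}\sum_{i:\,\ell_i\mid n}\ell_i+O(e^{(h-\eta)n}).$$
}

By Kaloshin's theorem, the condition on the exponents cannot be dropped from (II) or (III) in general. Our first theorem drops it for prevalent maps.
\medskip

\noindent{\bf Theorem A.} {\em A prevalent $f\in\cG$ has the following properties, where $h=h_{\rm top}(f)$.

{\rm (1)} Every $P_n(f)$ is finite, and Bowen's formula (\ref{Bowen}) holds.

{\rm (2)} If $h>0$, there is $\eta>0$ such that
$$P_n(f)=e^{nh}\sum_{i:\,\ell_i\mid n}\ell_i+O(e^{(h-\eta)n}).$$

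{\rm (3)} If $h>0$, then $\zeta_f(z)\prod_{i=1}^p(1-e^{h\ell_i}z^{\ell_i})$ extends to a holomorphic function without zeros on $\{|z|<e^{-h+\eta}\}$.
}
\medskip

The preprint \cite{LT} is used only for (2) and (3). Everything rests on a control of the periodic points that (II) and (III) leave out. Put
$$\cW_n(\chi):=\{x\in\Fix(f^n): x\text{ is not a $\chi$-saddle}\}.$$

\noindent{\bf Theorem B.} {\em A prevalent $f\in\cG$ has the following properties.

{\rm (1)} There is $C>0$ such that $\|(Df^n(x)-I)^{-1}\|\le e^{Cn}$ for all $n\ge1$ and all $x\in\Fix(f^n)$.

{\rm (2)} For every $\chi\ge0$,
$$\limsup_{n\to\infty}\frac1n\log^+\#\cW_n(\chi)\le\max\Big\{\chi,\frac{h_{\rm top}(f)}2\Big\}.$$
In particular, sinks, sources and elliptic points have growth rate at most $h_{\rm top}(f)/2$.
}
\medskip

Let us describe the proof. Two points of an orbit of period $n$ may be exponentially close. A bump function that separates them, taken in a fixed compact subset of $C^\infty$, has superexponentially small height, so bumps alone do not give (1). Kaloshin and Hunt perturb instead by polynomials vanishing at all points of the orbit except one point $x$. The strength of this perturbation is governed by
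\begin{equation}\label{sum}
\sum_{0<j<n}\log\frac1{|f^jx-x|},
\end{equation}
and we need this sum to be $O(n)$, at least for its close returns.

If a multiplier is near $1$, we take for $x$ the point where the corresponding eigenvector is longest. It behaves like a critical point in the sense of Pujals and Rodriguez Hertz \cite{PRH} (see also \cite{CP}). Down to a certain scale, a return to distance $e^{-20u}$ of $x$ reproduces a cancellation of size comparable to $u$ in the logarithm of the derivative, and the total amount of cancellation along the orbit is $O(n)$. This is a two-dimensional counterpart of the estimates of \cite{Pr,DPU} on the approach to critical points of rational maps. The reproduction is a binding argument in the manner of Benedicks and Carleson \cite{BC}; binding was applied to sums of the form (\ref{sum}), for the doubling map, by Fan, Schmeling and Shen \cite{FSS}. Below that scale the returns are almost affine, and they occupy at most two levels. All this is deterministic and is done in Section 2, where Theorem B (1) is reduced to a Diophantine condition (D). Section 3 shows that (D) holds almost surely. In Section 4 we count separately the orbits that have a well isolated point and those that have none. They give the two terms of the maximum in Theorem B (2).
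\medskip

We construct one compactly supported measure $\nu$ on $\cG$, with the identity in its support, such that for {\em every} $f_0\in\cG$ the theorems hold for $G\circ f_0$, for $\nu$-almost every $G$. By Fubini's theorem, any smooth finite-parameter family can therefore be $C^\infty$-approximated by one in which they hold at almost every parameter. This should be compared with \cite{As}. As in \cite{KH07}, the measure $\nu$ comes from a Hilbert cube. The formal definition of prevalence used there, through extensions to a tubular neighbourhood of $M$, is not the same as the group-theoretic one used here. The argument of Section 2 needs $\dim M=2$, and we make no claim in higher dimensions.

\section{Close returns of an almost neutral periodic orbit}

Embed $M$ in some $\R^d$, with diameter at most $1$. Distances and norms are Euclidean, and $\Pi_x$ is the orthogonal projection onto $T_xM$. Given $f\in\Diff^\infty(M)$, fix $\Lambda=e^L\ge e$ such that, for $F=f$ and $F=f^{-1}$, the maps $F$, $x\mapsto DF(x)\Pi_x$ and $x\mapsto\Pi_x$ are $\Lambda$-Lipschitz, and for $x,y\in M$
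\begin{equation}\label{Taylor}
\begin{split}
|Fy-Fx-DF(x)\Pi_x(y-x)|&\le\Lambda|y-x|^2,\\
|(I-\Pi_x)(y-x)|&\le\Lambda|y-x|^2 .
\end{split}
\end{equation}
For $x\in M$, an integer $\tau\ge1$ and a real $t\ge1$, put
$$I(x,\tau,t):=\sum_{\substack{0<|j|<\tau\\ |f^jx-x|\le e^{-t}}}\log\frac1{|f^jx-x|}\in[0,\infty].$$

\begin{definition}
The pair $(x,\tau)$ is {\em $B$-isolated} if $\tau+t^2+I(x,\tau,t)\le B$ for some $t\ge1$. It is {\em $(\eps,q)$-resonant} if, for $F=f$ or for $F=f^{-1}$, there are a unit vector $v\in T_xM\otimes\mathbb C$ and a root of unity $\zeta$ of order at most $q$ with
$$|F^\tau x-x|\le\eps,\qquad |DF^\tau(x)v-\zeta v|\le\eps .$$
The map $f$ satisfies {\em condition {\rm (D)}} if there are $K,B_0\ge1$ such that, for every $B\ge B_0$, no pair is both $B$-isolated and $(e^{-KB},e^B)$-resonant.
\end{definition}

These notions do not change when $f$ is replaced by $f^{-1}$. The aim of this section is the following implication.

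\begin{theorem}\label{thm:det}
If $f$ satisfies {\rm (D)}, then it satisfies Theorem B {\rm (1)}.
\end{theorem}

Fix an orbit $x_i=f^ix_0$ with $x_n=x_0$. The period $n$ need not be minimal. Put
$$s:=(\log n)^2 .$$
We assume $n$ so large, in terms of $\Lambda$, that each of the finitely many expressions $C(n\Lambda)^C$ with absolute constants met below is smaller than $e^{s/100}$.

\subsection{The defect $\Delta(J)$}
Let $A_i:=Df(x_i)\Pi_{x_i}$ and $A_{i,j}:=A_{j-1}\cdots A_i$, with $A_{i,i}=I$. Then $\|A_{i,j}\|=\|Df^{j-i}(x_i)\|$. We use the same notation for other sequences of linear maps. An interval $J=[a,b]$ always has integer endpoints, and $|J|=b-a$. Its {\em defect} is
$$\Delta(J):=\max_{a\le i\le k\le j\le b}\log\frac{\|A_{i,k}\|\,\|A_{k,j}\|}{\|A_{i,j}\|}\ge0 .$$
The defect increases with $J$, by at most $2L$ when $|J|$ increases by one. An isomorphism $Q$ of Euclidean planes satisfies
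\begin{equation}\label{inv}
\|Q^{-1}\|=\|Q\|/|\det Q| .
\end{equation}
So the defect of a piece of orbit is the same for $f$ and for $f^{-1}$.

\begin{lemma}\label{lem:total}
Let $J_0$ be an interval. For $u>0$, let $\Gamma(u)$ be the largest number of subintervals of $J_0$ with disjoint interiors and with defect greater than $u$. Then $\int_0^\infty\Gamma(u)\,du\le6L|J_0|$.
\end{lemma}

\begin{proof}
For $u\ge0$ put
$$\Phi(u):=\max\Big(\sum_{p=1}^m\log\|A_{t_{p-1},t_p}\|-(m-1)u\Big),$$
the maximum being over all subdivisions $t_0<\dots<t_m$ of $J_0$. This function is convex, piecewise affine and non-increasing, and $|\Phi|\le L|J_0|$. Fix $u>0$ where it is differentiable. An optimal subdivision then has $m-1=-\Phi'(u)$ interior points.

Suppose that $\|A_{i,k}\|\|A_{k,j}\|>e^{3u}\|A_{i,j}\|$ and $t_{p-1}\le i<k<j\le t_p$. Then
$$\|A_{t_{p-1},t_p}\|<e^{-3u}\|A_{t_{p-1},i}\|\,\|A_{i,k}\|\,\|A_{k,j}\|\,\|A_{j,t_p}\|,$$
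so adding $i,k,j$ would improve the subdivision. Hence every interval of defect greater than $3u$ has a point of the subdivision in its interior. Thus $\Gamma(3u)\le-\Phi'(u)$, and we integrate.
\end{proof}

For a periodic sequence, a large defect is already seen within two periods.

\begin{lemma}\label{lem:per}
Let $R_i:E_i\to E_{i+1}$ be a $\tau$-periodic sequence of isomorphisms of Euclidean planes. If its defect is at most $w$ on all intervals of length $2\tau$, then its defect on any interval $J$ is at most $5w+2\log(18(|J|+1))$.
\end{lemma}

\begin{proof}
The maps $Q_i:=R_{i,i+\tau}$ have a common spectral radius $\rho$. The Cayley--Hamilton theorem gives $\|Q_i^p\|\le(2p-1)\rho^{p-1}\|Q_i\|$ for $p\ge1$. As $\|Q_i\|^2\le e^w\|Q_i^2\|$, we get $\|Q_i\|\le3e^w\rho$. Hence $\|Q_i^2\|\le9e^w\rho^2$, and $\|Q_i^p\|\le6(p+1)e^w\rho^p$ for $p\ge0$. For $0\le r\le2\tau$ we have
$$\rho^{p+2}\le\|R_{i+r,i+2\tau}\|\,\|R_{i,i+p\tau+r}\|,\qquad \|R_{i,i+r}\|\,\|R_{i+r,i+2\tau}\|\le9e^{2w}\rho^2 .$$
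Together with $R_{i,i+p\tau+r}=R_{i,i+r}Q_i^p$, this yields
$$\frac{e^{-2w}}9\le\frac{\|R_{i,i+p\tau+r}\|}{\rho^p\|R_{i,i+r}\|}\le6(p+1)e^w .$$
Given $i\le k\le j$ in $J$, write $k-i=p\tau+r$ and $j-k=p'\tau+r'$ with $0\le r,r'<\tau$. Then
\begin{align*}
\|R_{i,k}\|\,\|R_{k,j}\|&\le36(|J|+1)^2e^{3w}\rho^{p+p'}\|R_{i,i+r+r'}\|\\
&\le324(|J|+1)^2e^{5w}\|R_{i,j}\|.\qedhere
\end{align*}
\end{proof}

\subsection{Binding}
For $0\le b\le n$, say that $[0,b]$ is {\em $u$-tame} if $\Delta([0,b])\le u$ and $\|Df^l(x_0)\|\le e^u$ for $0\le l\le b$. Say that $[-b,0]$ is $u$-tame if the same holds for $f^{-1}$.

\begin{lemma}\label{lem:bind}
Let $u\ge s$.

{\rm (1)} Let $J=[a,b]$ satisfy $|J|\le2n$ and $\Delta(J)\le u$. If $\|A'_l-A_l\|\le\eta\le e^{-3u}$ for $a\le l<b$, then
$$\|A'_{i,j}-A_{i,j}\|\le e^{2u}\eta\,\|A_{i,j}\|\qquad(a\le i\le j\le b).$$
In particular, the defects of the two sequences on any subinterval of $J$ differ by at most $1$.

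{\rm (2)} Let $[0,b]$ be $u$-tame, $y\in M$ and $\delta:=|y-x_0|\le e^{-3u}$. Then for $0\le l\le b$
$$|f^ly-x_l|\le2e^u\delta,\qquad|f^ly-x_l-A_{0,l}(y-x_0)|\le e^{4u}\delta^2 .$$
\end{lemma}

\begin{proof}
On an interval of defect at most $u$, for $i\le k<j$ we have
\begin{equation}\label{split}
\|A_{k+1,j}\|\,\|A_{i,k}\|\le\Lambda\|A_{k+1,j}\|\,\|A_{i,k+1}\|\le\Lambda e^u\|A_{i,j}\| .
\end{equation}

(1) Write $A'_{i,j}-A_{i,j}=\sum_{k=i}^{j-1}A_{k+1,j}(A'_k-A_k)A'_{i,k}$. By induction on $j$ we may assume $\|A'_{i,k}\|\le2\|A_{i,k}\|$ for $k<j$. By (\ref{split}) the sum has norm at most $4n\Lambda e^u\eta\|A_{i,j}\|\le e^{2u}\eta\|A_{i,j}\|$, and $e^{2u}\eta\le e^{-u}$.

(2) Put $z_l=f^ly-x_l$. By (\ref{Taylor}), $z_l-A_{0,l}z_0=\sum_{k<l}A_{k+1,l}r_k$ with $|r_k|\le\Lambda|z_k|^2$. Assume inductively that $|z_k|\le2\delta\|A_{0,k}\|$ for $k<l$. By (\ref{split}) and tameness,
$$|z_l-A_{0,l}z_0|\le4n\Lambda^2e^{2u}\delta^2\|A_{0,l}\|\le e^{3u}\delta^2\|A_{0,l}\|\le\delta\|A_{0,l}\| .$$
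This closes the induction and gives both estimates.
\end{proof}

We shall twice use the following construction. Let $J=[a,b]$ with $|J|\ge\tau$, and suppose that $|x_l-x_{l'}|\le\eta<1/\Lambda$ whenever $l,l'\in J$ are congruent modulo $\tau$. Let $\bar l$ be the representative of $l$ modulo $\tau$ in $[a,a+\tau)$. The {\em periodic approximation} on $J$ is the $\tau$-periodic sequence $A'_l:=\Pi_{x_{\overline{l+1}}}A_{\bar l}$. Each $A'_l$ is an isomorphism from $T_{x_{\bar l}}M$ to $T_{x_{\overline{l+1}}}M$, extended by zero on the normal space. Since $A_l=\Pi_{x_{l+1}}A_l$,
\begin{equation}\label{approx}
\|A'_l-A_l\|\le2\Lambda^2\eta\qquad(a\le l<b).
\end{equation}

\subsection{Proof of $\int N(t)\,dt=O(n)$}
From now on, $Df^n$ has along the orbit an eigenvalue $\lambda$ with
$$\gamma:=|\lambda-1|\le1/2 .$$
Let $v_0$ be a complex eigenvector and $v_i=Df^i(x_0)v_0$. The sequence $|v_i||\lambda|^{-i/n}$ is $n$-periodic. We move the origin of time to a point where it is largest, and normalize $|v_0|=1$. Then
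\begin{equation}\label{crit}
|v_l|\le2\qquad(|l|\le n).
\end{equation}
Put
$$\delta_j:=|x_j-x_0|,\qquad N(t):=\#\{0\le j<n:\delta_j\le e^{-t}\}.$$
Let $u_*$ be the least $u\ge s$ for which $[0,n]$ or $[-n,0]$ is $u$-tame. We have $u_*\le2Ln$.

\begin{prop}\label{prop:main}
There is $C_1$, depending only on $\Lambda$, such that
$$\int_{20s}^{20u_*}N(t)\,dt\le C_1n .$$
\end{prop}

\begin{proof}
Let $\Gamma$ be as in Lemma \ref{lem:total}, for $J_0=[-n,2n]$. It is enough to prove
\begin{equation}\label{NG}
N(20u)\le3\,\Gamma(u/20)\qquad(s\le u<u_*).
\end{equation}
Fix such a $u$. Let $a,b\le n$ be the least integers for which $[-a,0]$ and $[0,b]$ are not $u$-tame. Both intervals are $2u$-tame.

{\em Step 1: $\Delta([-a,b])>u/2$.} This is clear if one of the two halves has defect greater than $u$. Otherwise $P:=Df^b(x_0)$ and $Q:=Df^{-a}(x_0)$ both have norm greater than $e^u$. Complete $v_0$ to a unitary basis $(v_0,v')$. By Cramer's rule and (\ref{crit}),
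$$\|PQ^{-1}\|\le\frac{|Pv_0||Qv'|+|Pv'||Qv_0|}{|\det Q|}\le\frac{2(\|P\|+\|Q\|)}{|\det Q|}.$$
With (\ref{inv}), this gives $\|P\|\|Q^{-1}\|/\|PQ^{-1}\|\ge e^u/4$, as required.

Let $J\subset[-a,b]$ be a minimal interval with $\Delta(J)>u/2$. Then $\Delta(J)\le u$. Let $\cR:=\{j\in\Z:\delta_j\le e^{-20u}\}$, and let $\tau\le n$ be the smallest gap between elements of $\cR$. Lemma \ref{lem:bind} (2), applied with $2u$ to $f$ and to $f^{-1}$, gives
\begin{equation}\label{copy}
|x_{j+l}-x_l|\le2e^{-18u}\qquad(j\in\cR,\ l\in J).
\end{equation}

{\em Step 2: there is $J'\subset J$ with $|J'|\le3\tau$ and $\Delta(J')>u/15$.} We may assume $|J|>3\tau$. Choose $j$ with $j,j+\tau\in\cR$. If $l,l+\tau\in J$, then both $x_l$ and $x_{l+\tau}$ are within $2e^{-18u}$ of $x_{j+\tau+l}$, by (\ref{copy}). So the periodic approximation on $J$ is defined, with $\eta=8ne^{-18u}$, and Lemma \ref{lem:bind} (1) applies to it. Every interval of length $2\tau$ is a translate of a subinterval of $J$ by a multiple of $\tau$. If there were no $J'$, Lemma \ref{lem:per} would therefore give
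$$\Delta(J)\le5\Big(\frac u{15}+1\Big)+2\log(18(2n+1))+1<\frac u2,$$
which is false.

{\em Step 3: counting.} By (\ref{copy}) and Lemma \ref{lem:bind} (1), we have $\Delta(J'+j)>u/15-1>u/20$ for all $j\in\cR$. There are $N(20u)$ elements $j$ in $\cR\cap[0,n)$. Keeping every third one, we get intervals $J'+j\subset J_0$ with disjoint interiors. This proves (\ref{NG}).
\end{proof}

\subsection{Deep returns occupy at most two levels}
In this subsection and the next, $u=u_*$. Replacing $f$ by $f^{-1}$ if necessary, we assume that $[0,n]$ is $u$-tame. This does not change $N$, and in either case $|Df^n(x_0)v_0-v_0|\le2\gamma$.

Put $U_1:=20u$. Once $U_k$ is defined, let
$$\cR_k:=\{j\in\Z:\delta_j\le e^{-U_k}\},\qquad\tau_k:=\gcd\cR_k,\qquad\rho_k:=\max_{j\in\cR_k}\delta_j .$$
Note that $\tau_k$ divides $n$. If $\rho_k=0$ the construction stops. Otherwise we set
\begin{equation}\label{U}
U_{k+1}:=\log(1/\rho_k)+20u\le2\log(1/\rho_k).
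\end{equation}
By Lemma \ref{lem:bind} (2) and periodicity, $|x_{l+j}-x_l|\le2e^u\rho_k$ for $j\in\cR_k$ and all $l\in\Z$. Modulo $n$, each multiple of $\tau_k$ is a sum of fewer than $n$ elements of $\cR_k$. Hence
\begin{equation}\label{group}
|x_{l+j}-x_l|\le e^{2u}\rho_k\qquad(l\in\Z,\ j\in\tau_k\Z).
\end{equation}

\begin{prop}\label{prop:levels}
{\rm (1)} The construction stops at some $k\le3$.

{\rm (2)} If $\gamma\le e^{-20u}$, then $(x_0,\tau_k)$ is $(\max\{\rho_k,\gamma\}^{1/5},n)$-resonant.

{\rm (3)} For $t\ge1$ we have $I(x_0,\tau_k,4t)\le\frac{8\tau_k}n\int_{[t,U_k]}N$, the integral being zero if $t\ge U_k$.
\end{prop}

\begin{proof}
(1) Suppose that $\rho_1,\rho_2,\rho_3>0$. Choose $j_k\in\cR_k$ with $\delta_{j_k}=\rho_k$, and put
$$\xi_k:=\frac{x_{j_k}-x_0}{\rho_k},\qquad S_k:=\frac{\tau_k}n\sum_{0\le l<n,\ \tau_k\mid l}A_{0,l}.$$
Then $|\xi_k|=1$ and $\|S_k\|\le e^u$. By Lemma \ref{lem:bind} (2),
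$$\big|A_{0,l}\xi_i-(x_{j_i+l}-x_l)/\rho_i\big|\le e^{4u}\rho_i\qquad(0\le l\le n).$$
Average over the multiples $l$ of $\tau_k$ in $[0,n)$. For $i=k$ the vectors $x_{j_k+l}-x_l$ have sum zero, because $\tau_k\mid j_k$. For $i<k$ each $x_{j_i+l}-x_l$ is within $2e^{2u}\rho_k$ of $x_{j_i}-x_0$, by (\ref{group}). Since $\rho_i\le e^{-20u}$ and $\rho_k\le e^{-20u}\rho_i$, we obtain, with $\eps:=e^{-15u}$,
$$|S_k\xi_k|\le\eps,\qquad|S_k\xi_i-\xi_i|\le\eps\quad(i<k).$$
By (\ref{Taylor}), the three vectors $\xi_i$ are within $\Lambda e^{-20u}$ of the plane $T_{x_0}M$. So $|c_1\xi_1+c_2\xi_2+c_3\xi_3|\le\eps$ for some $c_i$ with $\max|c_i|=1$. Applying $S_3$ gives $|c_1\xi_1+c_2\xi_2|\le2e^u\eps$, hence $|c_3|\le3e^u\eps$. Applying $S_2$ to $c_1\xi_1+c_2\xi_2$ gives $|c_1|\le3e^{2u}\eps$, hence $|c_2|\le5e^{2u}\eps$. This contradicts $\max|c_i|=1$.

(2) Write $\tau=\tau_k$, $q=n/\tau$ and $\theta=\max\{\rho_k,\gamma\}\le e^{-20u}$. Consider the endomorphism $R:=\Pi_{x_0}Df^\tau(x_0)$ of $T_{x_0}M$. The product of the periodic approximation on $[0,n]$ is $R^q$. By (\ref{group}), (\ref{approx}) and Lemma \ref{lem:bind} (1),
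$$\|R^q-Df^n(x_0)\|\le e^{6u}\theta .$$
Thus $|(R^q-I)v_0|\le2e^{6u}\theta$ and $\|R^q-I\|\le2e^u$, so that $|\det(R^q-I)|\le4e^{7u}\theta$. Some eigenvalue $\mu$ of $R$ then satisfies $|\mu^q-1|\le2e^{7u/2}\theta^{1/2}\le\theta^{1/4}$. It lies within $2\theta^{1/4}$ of a $q$-th root of unity $\zeta$. For a corresponding unit eigenvector $v$,
$$|Df^\tau(x_0)v-\zeta v|\le\|\Pi_{x_\tau}-\Pi_{x_0}\|e^u+2\theta^{1/4}\le\Lambda e^{3u}\theta+2\theta^{1/4}\le\theta^{1/5}.$$
Also $|x_\tau-x_0|\le e^{2u}\theta\le\theta^{1/5}$.

(3) Let $0<j<\tau_k$ and suppose that $w_j:=\log(1/\delta_j)\ge4t$. As $j\notin\cR_k$, we have $w_j<U_k$. For $j'\equiv j$ modulo $\tau_k$, (\ref{group}) gives
$$\delta_{j'}\le e^{-w_j}+e^{-9U_k/10}\le e^{-w_j/2}.$$
So each of the $n/\tau_k$ such $j'$ in $[0,n)$ is counted by $N$ throughout $[t,w_j/2]$. This is a subinterval of $[t,U_k]$ of length at least $w_j/4$. Summing over $j$, we get $\frac n{4\tau_k}\sum w_j\le\int_{[t,U_k]}N$. The indices $-\tau_k<j<0$ are treated in the same way.
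\end{proof}

\subsection{Proof of Theorem \ref{thm:det}}
We first show that $\gamma\ge e^{-Cn}$ for large $n$, with $C$ depending only on $\Lambda$ and $K$. Since $u\le2Ln$, we may assume $\gamma\le e^{-20u}$.

Suppose that at level $k$ we have a constant $C_k$ and a number $t_k\ge s$, bounded by a fixed power of $\log n$, with
\begin{equation}\label{ind}
\int_{[t_k,U_k]}N\le C_kn .
\end{equation}
For $k=1$ this is Proposition \ref{prop:main}, with $t_1=20s$. By Proposition \ref{prop:levels} (3), the pair $(x_0,\tau_k)$ is $B_k$-isolated, where
$$B_k:=(1+8C_k)\tau_k+16t_k^2 .$$
For large $n$ we have $\max\{B_0,\log n\}\le B_k\le(2+8C_k)n$. Condition (D) and Proposition \ref{prop:levels} (2) then give $\max\{\rho_k,\gamma\}>e^{-5KB_k}$.

{\bf Case 1.} $\gamma>e^{-5KB_k}$. This is the bound we want.

{\bf Case 2.} $\rho_k>e^{-5KB_k}$. Then the construction continues, and $U_{k+1}\le10KB_k$ by (\ref{U}). Put $t_{k+1}:=160Kt_k^2$. As $N\le n/\tau_k$ on $[U_k,\infty)$,
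$$\int_{[t_{k+1},U_{k+1}]}N\le C_kn+\frac n{\tau_k}(U_{k+1}-t_{k+1})^+\le\big(C_k+10K(1+8C_k)\big)n .$$
This is (\ref{ind}) at level $k+1$.

By Proposition \ref{prop:levels} (1), Case 1 occurs for some $k\le3$. So for large $n$ and all $x\in\Fix(f^n)$, both eigenvalues of $Df^n(x)$ are at distance at least $e^{-Cn}$ from $1$. By (\ref{inv}), $\|(Df^n(x)-I)^{-1}\|\le2\Lambda^ne^{2Cn}$. For each of the remaining $n$, the number $1$ is not an eigenvalue, since it would also be one for all multiples of $n$. The set $\Fix(f^n)$ is compact, so these $n$ are covered by increasing the constant. \qed

\section{Almost sure validity of condition (D)}

\subsection{The measure $\nu$}\label{sect:nu}
Choose a diffeomorphism $\Psi$ from a neighbourhood of the zero section of $T^*M$ onto a neighbourhood of the diagonal of $M\times M$, with $\Psi(0_m)=(m,m)$. For $\cG=\Diff^\infty(M)$ we use the exponential map. For $\cG=\Diff^\infty_\omega(M)$ we take $\Psi$ symplectic for $\omega\oplus(-\omega)$, by Weinstein's Lagrangian neighbourhood theorem \cite{We}. If $\sigma$ is a $C^1$-small smooth $1$-form, then $\Psi\circ\sigma=(\alpha_\sigma,\beta_\sigma)$ is a pair of diffeomorphisms near the identity. We put
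$$G_\sigma:=\beta_\sigma\circ\alpha_\sigma^{-1}.$$
Its graph is $\Psi(\sigma(M))$. In the second case $G_\sigma$ preserves $\omega$ whenever $\sigma$ is closed.

Fix a smooth function $\varphi$ on $\R^d$, equal to $1$ on $\{|x|\le2\}$ and to $0$ on $\{|x|\ge3\}$. For $k\ge1$ let $Z_k$ be a maximal $e^{-k}$-separated subset of $M$, so that $\#Z_k=O(e^{2k})$. For $z\in Z_k$ and a multi-index $\mathbf p$, define
$$\psi_{k,z,\mathbf p}(x):=e^{-k^2-|\mathbf p|}\,\varphi(e^k(x-z))\,(x-z)^{\mathbf p}.$$
Let $x^1,\dots,x^d$ be the coordinates of $\R^d$. The family $(\sigma_\iota)_{\iota\in\cI}$ consists of the restrictions to $M$ of the forms $d\psi_{k,z,\mathbf p}$ and, only when $\cG=\Diff^\infty(M)$, also of the forms $\psi_{k,z,\mathbf p}\,dx^i$. For every $r$ we have $\sum_\iota\|\sigma_\iota\|_{C^r}<\infty$.

Give $\Omega:=[-\kappa,\kappa]^{\cI}$ the product of the normalized Lebesgue measures. For $a\in\Omega$ put $\sigma_a=\sum a_\iota\sigma_\iota$, and write $G_a,\alpha_a,\beta_a$ for the associated maps. We take $\kappa$ so small that all $\alpha_a^{\pm1}$ and $\beta_a^{\pm1}$ exist and are $2$-Lipschitz. The map $a\mapsto G_a\in\cG$ is continuous, and $\nu$ is its distribution.

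Fix $f_0\in\cG$ and put $f_a:=G_a\circ f_0$. In this section $C$ and $c$ denote positive constants that depend only on $f_0$ and on the choices above.

\begin{theorem}\label{thm:D}
For almost every $a\in\Omega$, the map $f_a$ satisfies {\rm (D)}.
\end{theorem}

The proof combines an interpolation with a discretization of the initial point. Both devices come from \cite{KH07}.

\subsection{Perturbation at an isolated point}
The {\em variation field} of a $1$-form $\theta$ at $a$ is the vector field $Y$ defined by $\frac d{dt}G_{\sigma_a+t\theta}|_{t=0}=Y\circ G_a$. Differentiating $G_\sigma\circ\alpha_\sigma=\beta_\sigma$, we find
\begin{equation}\label{var}
Y(\beta_a(m))=T_a(m)\,\theta(m).
\end{equation}
Here $T_a(m)$ is the restriction of $D\Psi(\sigma_a(m))$ to the vertical space $T_m^*M$, followed by $(v,v')\mapsto v'-DG_av$. The kernel of the last map is the tangent plane of the graph of $G_a$, and it is transverse to the image of the vertical space. So $T_a(m)$ is invertible. By compactness, $T_a(m)^{\pm1}$ is uniformly bounded.

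Let $\cI_B$ be the set of indices with $k\le B+4$ and $|\mathbf p|\le4B+2$. For $B\ge1$ it has at most $e^{CB}$ elements.

\begin{lemma}\label{lem:interp}
Let $(x,\tau)$ be $B$-isolated for $f_a$. Prescribe either $Y(x)=w$ with $|w|\le1$, or $Y(x)=0$ and $DY(x)=E$ with $\tr E=0$ and $\|E\|\le1$. Then there is $\theta=\sum_{\iota\in\cI_B}b_\iota\sigma_\iota$ with $\sum|b_\iota|\le e^{CB}$, whose variation field $Y$ is as prescribed and has zero $1$-jet at $f_a^{-j}x$ for $0<j<\tau$.
\end{lemma}

\begin{proof}
Put $m=\beta_a^{-1}(x)$ and $m_j=\beta_a^{-1}(f_a^{-j}x)$. We first find a form $\theta_0$ that meets the prescription at $x$ alone. By (\ref{var}), the first kind of prescription is a condition on $\theta_0(m)$. The second kind reads $\theta_0(m)=0$ and $T_a(m)D\theta_0(m)=E\,D\beta_a(m)$. If $\cG=\Diff^\infty(M)$, both are met by $\theta_0=\sum p_i\,dx^i$ with affine functions $p_i$. In the area-preserving case we take $\theta_0=dp$, with $p$ a polynomial of degree at most two and $p(m)=0$. Indeed, exact forms have divergence-free variation fields. So the three-dimensional space of Hessians at $m$ is mapped injectively into the traceless endomorphisms, hence onto them. In both cases the coefficients can be taken bounded by $C$.

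Let $t$ be as in the definition of $B$-isolation, let $k=\lceil t\rceil+3$, and choose $z\in Z_k$ with $|z-m|\le e^{-k}$. Define
$$g(y):=\varphi(e^k(y-z))\prod_j\frac{|y-m_j|^4}{|m-m_j|^4},$$
the product being over those $0<j<\tau$ with $|f_a^{-j}x-x|\le e^{-t}$. If $|m_j-z|\le3e^{-k}$, then $|f_a^{-j}x-x|\le8e^{-k}\le e^{-t}$. Hence $g$ has zero $2$-jet at every $m_j$, while $g(m)=1$.

Take $\theta=g\theta_0$ in the first case and $\theta=d(gp)$ in the second. Then $\theta(m)=\theta_0(m)$, and if this value is zero the $1$-jets at $m$ agree. The $1$-jet of $\theta$ vanishes at every $m_j$, and (\ref{var}) transfers this to $Y$. Finally, expand the polynomial factors in powers of $y-z$. The coefficients of $|y-m_j|^2$ have absolute sum at most $4d$. So $\theta$ is a combination of the $\sigma_\iota$ with $\iota\in\cI_B$, and
$$\sum|b_\iota|\le Ce^{k^2+4\tau+2}(4d)^{2\tau}\,2^{4\tau}e^{4I(x,\tau,t)}\le e^{CB}.\qedhere$$
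\end{proof}

\begin{lemma}\label{lem:sub}
Let $\Phi:[-\kappa,\kappa]^3\to\R^3$ have first and second derivatives bounded by $H\ge1$. For every Borel set $S\subset\R^3$,
$$\Leb\{t:\Phi(t)\in S,\ |\det D\Phi(t)|\ge1/H\}\le CH^{13}\Leb(S).$$
\end{lemma}

\begin{proof}
At a point of this set, $\|D\Phi^{-1}\|\le CH^3$. Cut the cube into at most $CH^{12}$ cubes of side at most $cH^{-4}$. Then $\Phi$ is injective on each small cube that meets the set, and we change variables on each of them.
\end{proof}

\subsection{Proof of Theorem \ref{thm:D}}
Let $B\ge1$ be an integer, and put $\eta=e^{-K'B}$ and $\eps=\eta^{14}$. The constant $K'$ is large, and the constants $C$ below do not depend on it. We estimate the probability that $f=f_a$ has a pair $(x,\tau)$ that is $B$-isolated and $(\eps,e^B)$-resonant. Note that $\tau\le B$.

Put $y=f^{-\tau}x$. Then $|f^\tau y-y|\le e^{CB}\eps$, and $Df^\tau(y)$ has a unit approximate eigenvector, with error at most $e^{CB}\eps$, for a root of unity $\zeta$ of order at most $e^B$. If the resonance holds with $F=f^{-1}$, this is seen with the vector $DF^\tau(x)v$ and the inverse root. If it holds with $F=f$, use the vector $\Pi_yv$ and the fact that $f^{-\tau}$ and $x'\mapsto Df^\tau(x')\Pi_{x'}$ are $e^{CB}$-Lipschitz.

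Fix $r_0>0$ and finitely many smooth maps $M\to\R^2$ such that on each closed ball of radius $r_0$ one of them is a chart, with uniform bounds. Take an $\eps$-dense subset of $M$ with at most $C\eps^{-2}$ points. To each of its points $z$ attach one of these maps, $\pi$, which is a chart on $B(z,r_0)$. For $y'\in B(z,r_0)$ and $a'\in\Omega$ define
$$X(y',a'):=\pi(f_{a'}^\tau y')-\pi(y'),\qquad Q(y',a'):=D(\pi\circ f_{a'}^\tau)(y')\,D\pi(y')^{-1}.$$
Choose $z$ with $|z-y|\le\eps$. At $(y,a)$, both $|X|$ and $|\det(Q-\zeta I)|$ are at most $e^{CB}\eps$. So is the absolute value of
$$g_\zeta(Q):=\tr Q-(1+\det Q)\operatorname{Re}\zeta=-\operatorname{Re}\big(\zeta^{-1}\det(Q-\zeta I)\big).$$

To first order, the forms of Lemma \ref{lem:interp} affect only the last step of the orbit $y,fy,\dots,f^\tau y=x$. Those of the first kind move $X$ in any chosen direction. Those of the second kind give $\dot X=0$ and $\dot Q=EQ$, where $E$ is now read in the chart. Let $Q^\circ$ be the traceless part of $Q(y,a)$, and $|Q^\circ|$ its Hilbert--Schmidt norm.

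{\bf Case 1.} $|Q^\circ|\ge\eta$. Put $\Phi=(X,g_\zeta(Q))$. For $E=(Q^\circ)^T/|Q^\circ|$, the determinant of $Q$ is stationary, and the derivative of $g_\zeta(Q)$ is $\tr(EQ)=|Q^\circ|\ge\eta$.

{\bf Case 2.} $|Q^\circ|<\eta$. Put $\Phi=(X,Q_{12})$, and note that $|Q_{12}|,|Q_{21}|<\eta$. Since $|\det Q|\ge e^{-CB}$, we have $|Q_{22}|\ge e^{-CB}$. For $E=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, the derivative of $Q_{12}$ is $Q_{22}$.

In both cases we have three directions of $\ell^1$-norm at most $e^{CB}$, supported in $\cI_B$, on which the derivative of $\Phi$ is block triangular. Expand its determinant by multilinearity. We find three coordinates $a_\iota$, with $\iota\in\cI_B$, for which the Jacobian $\mathcal J$ of $\Phi$ satisfies $|\mathcal J|\ge e^{-CB}\eta$ in Case 1 and $|\mathcal J|\ge e^{-CB}$ in Case 2. The derivatives of $\Phi$ of order at most two, in $y'$ and these three coordinates, are everywhere bounded by $e^{CB}$. We may therefore replace $y$ by $z$. It follows that $a$ belongs to an event of one of the following two forms, all functions being evaluated at $(z,a)$:
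\begin{align*}
&|X|\le e^{CB}\eps,&&|g_\zeta(Q)|\le e^{CB}\eps,&&|\mathcal J|\ge e^{-CB}\eta;\\
&|X|\le e^{CB}\eps,&&|Q_{12}|\le2\eta,&&|\mathcal J|\ge e^{-CB}.
\end{align*}
An event is specified by $z$, $\tau$, $\zeta$ and the three indices, so there are at most $e^{CB}\eps^{-2}$ of them. Fix all the other coordinates and apply Lemma \ref{lem:sub}. The two forms have probability at most $e^{CB}\eta^{-13}\eps^3$ and $e^{CB}\eps^2\eta$ respectively. The total is at most $2e^{CB}\eta$, which is summable in $B$ when $K'$ is large. The Borel--Cantelli lemma gives (D) for integers $B$ with $K=14K'$, and hence for real $B$ with $K=28K'$. \qed

\section{Growth of $\#\cW_n(\chi)$ and of $P_n(f)$}

We keep $s=(\log n)^2$. A point $x\in\Fix(f^n)$ is {\em solitary} if
$$|f^jx-x|>e^{-s}\qquad(0<j<n).$$
It is {\em crowded} if no point of its orbit is solitary. In particular, points of least period smaller than $n$ are crowded. The Bowen balls are
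$$B_n(x,\eps):=\{y\in M:|f^jy-f^jx|\le\eps\text{ for }0\le j\le n\}.$$
The next three subsections bound the number of periodic points in one Bowen ball, the weight of the solitary points, and the number of Bowen balls needed for the crowded points. The last one puts these bounds together.

\subsection{Periodic points in a Bowen ball}
For $\chi$-saddles with $\chi>0$, the next statement holds for all $C^\infty$ surface diffeomorphisms \cite{Bu}. Exponential non-degeneracy can take the place of the condition on the exponents.

\begin{prop}\label{prop:local}
Let $f\in\Diff^\infty(M)$ satisfy Theorem B {\rm (1)}. For every $\eta>0$ there are $\eps,C>0$ such that each $B_n(x,\eps)$ contains at most $Ce^{2\eta n}$ points of $\Fix(f^n)$.
\end{prop}

We use the reparametrization theorem of Yomdin \cite{Yo} and Gromov \cite{Gr}; see also \cite{Buz}.

\begin{lemma}\label{lem:Yomdin}
Let $f:M\to M$ be $C^\infty$, let $r\ge1$ be an integer and let $\eta>0$. There are $\eps,C>0$ such that each $B_n(x,\eps)$ is covered by the images of at most $Ce^{\eta n}$ maps $\phi:[0,1]^2\to M$ of class $C^r$ with $\|f^j\circ\phi\|_{C^r}\le C$ for $0\le j\le n$.
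\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:local}]
The second derivative of $f^n$ grows at most exponentially. By Taylor's formula and the hypothesis, there is $C'$ such that for all $n$, all $p\in\Fix(f^n)$ and $y\in M$,
$$|y-p|\le e^{-C'n}\ \Longrightarrow\ |f^ny-y|\ge e^{-C'n}|y-p| .$$
Put $\delta=e^{-2C'n}$. A connected subset of $\{y:|f^ny-y|<\delta\}$ that contains $p$ cannot meet the sphere $|y-p|=e^{-C'n}$. So it contains no other point of $\Fix(f^n)$.

Choose $r\ge4C'/\eta$ and apply Lemma \ref{lem:Yomdin}. For each $\phi$ consider $F:=f^n\circ\phi-\phi$, with values in $\R^d$. Cut $[0,1]^2$ into at most $C\delta^{-2/r}\le Ce^{\eta n}$ squares, on each of which $F$ is within $\delta/3$ of a polynomial map $P$ of degree less than $r$. In such a square the zeros of $F$ lie in the semi-algebraic set $\{|P|\le\delta/3\}$. The number of its connected components is bounded in terms of $r$, and $|F|<\delta$ on it. So the image under $\phi$ of each component contains at most one point of $\Fix(f^n)$.
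\end{proof}

\subsection{Solitary points}
The following estimate is of Kac--Rice type.

\begin{prop}\label{prop:sol}
Fix $f_0\in\cG$. For almost every $a\in\Omega$, for all large $n$, and for $F=f_a$ and $F=f_a^{-1}$,
$$\sum_x\frac1{|\det(DF^n(x)-I)|}\le e^{10s^2},$$
the sum being over the solitary $x\in\Fix(f_a^n)$ at which the determinant is not zero.
\end{prop}

\begin{proof}
We treat $F=f_a$, with the larger sum obtained by replacing $e^{-s}$ by $e^{-2s}$ in the definition of a solitary point. This also covers $F=f_a^{-1}$. Indeed, $f_a^{-1}$ is conjugate by the fixed map $f_0$ to $G_a^{-1}\circ f_0^{-1}$, and $G_a^{-1}$ is given by the construction of Section \ref{sect:nu} with the two factors of $M\times M$ exchanged. The sum is lower semi-continuous in $a$, hence measurable. By Markov's inequality and the Borel--Cantelli lemma, it suffices to bound its mean by $e^{9s^2}$ for large $n$.

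Let $k=\lceil2s\rceil+3$. Fix $z\in Z_k$ and two coordinates $x^i,x^{i'}$. Let $t=(t_1,t_2)$ be the coefficients of the two forms $d\psi_{k,z,\mathbf p}$ for which $(x-z)^{\mathbf p}$ is $x^i-z^i$ or $x^{i'}-z^{i'}$. These forms equal $e^{-k^2-1}dx^i$ and $e^{-k^2-1}dx^{i'}$ on $B(z,2e^{-k})$, and they vanish outside $B(z,3e^{-k})$. Freeze all the other coefficients, and write $\sigma_t,G_t,\beta_t,f_t$. Let $\Sigma$ be the set of $(x,t)\in M\times(-\kappa,\kappa)^2$ such that
\begin{itemize}
\item $f_t^nx=x$;
\item $m:=\beta_t^{-1}(x)$ satisfies $|m-z|<2e^{-k}$, and $dx^i\wedge dx^{i'}$ has norm greater than $1/d$ on $T_mM$;
\item $|\beta_t^{-1}(f_t^jx)-z|>3e^{-k}$ for $0<j<n$.
\end{itemize}
Since $8e^{-k}\le e^{-2s}$, for almost every $a$ each point in our sum occurs in $\Sigma$ for some choice of $z,i,i'$.

{\bf Claim.} The projection $\Sigma\to M$ is injective.

Let $(x,t),(x,t')\in\Sigma$. A relation $G_t(y)=y'$ means that $\Psi^{-1}(y,y')=\sigma_t(m')$, where $m'=\beta_t^{-1}(y')$. If $|m'-z|>3e^{-k}$, then $\sigma_t(m')=\sigma_{t'}(m')$, and so $G_{t'}(y)=y'$. By induction $f_t^jx=f_{t'}^jx$ for $j<n$. At the last step $G_t$ and $G_{t'}$ send the same point to $x$. Hence $m$ is the same for $t$ and $t'$, and $\sigma_t(m)=\sigma_{t'}(m)$. The second condition then forces $t=t'$.

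At a point of $\Sigma$, only the last step contributes to $\partial_tf_t^n(x)$. By (\ref{var}), $|\det\partial_tf_t^n(x)|\ge ce^{-2k^2}$. By the implicit function theorem and the claim, $\Sigma$ is the graph of a smooth map $t=\mathbf t(x)$ over an open subset of $M$, and
$$|\det D\mathbf t(x)|\le Ce^{2k^2}\,|\det(Df^n_{\mathbf t(x)}(x)-I)| .$$
The area formula now gives, omitting the terms with zero denominator,
$$\int\sum_{x:\,\mathbf t(x)=t}\frac{dt}{|\det(Df_t^n(x)-I)|}\le Ce^{2k^2}\operatorname{area}(M).$$
Integrate over the frozen coefficients and sum over $z,i,i'$. The mean is at most $Ce^{2k^2+2k}$, which is less than $e^{9s^2}$ for large $n$.
\end{proof}

\subsection{Crowded points}
After a close return, an orbit repeats for a while what it has already done, and this stretch needs no new information. The same observation underlies the covers of strongly recurrent points in \cite[Section 4]{FSS}. We organize the count by a parsing of Lempel--Ziv type \cite{ZL}.

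\begin{prop}\label{prop:crowd}
Let $f\in\Diff^\infty(M)$, $h=h_{\rm top}(f)$ and $\eps,\eta>0$. For large $n$, the crowded points of $\Fix(f^n)$ are covered by at most $e^{(h/2+\eta)n}$ Bowen balls $B_n(\cdot,\eps)$.
\end{prop}

\begin{proof}
By the definition of entropy, there are $C\ge1$ and, for each $\ell\ge1$, a cover $\mathcal U_\ell$ of $M$ by at most $Ce^{(h+\eta)\ell}$ sets whose images under $f^j$, $0\le j<\ell$, have diameter at most $\eps/2$. Put $m=\lfloor s/(4L)\rfloor$.

Let $x$ be crowded and $x_i=f^ix$. On $\{0,\dots,n-1\}$, consider the equivalence relation generated by $|x_i-x_j|\le e^{-s}$. Call $i$ {\em new} if it is the least element of its class. Each class has at least two elements, so at most $n/2$ times are new. If $i$ is not new, there is $j<i$ with $|x_i-x_j|\le ne^{-s}$. Then
\begin{equation}\label{old}
|x_{i+l}-x_{j+l}|\le ne^{-3s/4}\le e^{-s/2}\qquad(0\le l<m).
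\end{equation}

Cut $\{0,\dots,n-1\}$ into blocks from left to right. If the first time $i$ not yet used is not new, take the next $m$ times, or all the remaining ones if there are fewer, and record a time $j<i$ as in (\ref{old}). If $i$ is new, take the longest run of new times starting at $i$, say of length $\ell$, and record an element of $\mathcal U_\ell$ containing $x_i$. There are at most $2n/m+3$ blocks, and those of the second kind have total length at most $n/2$. The number of possible records, including the positions and kinds of the blocks, is therefore at most
$$(4Cn^2)^{2n/m+3}\,e^{(h+\eta)n/2}=e^{(h+\eta)n/2+O(n/\log n)} .$$

Let $x$ and $x'$ have the same record. In a block of the second kind, $|x_i-x'_i|\le\eps/2$. In a block of the first kind, by (\ref{old}), $|x_i-x'_i|$ exceeds the distance at some earlier time by at most $2e^{-s/2}$. So $|x_i-x'_i|\le\eps/2+2ne^{-s/2}\le\eps$ for $0\le i<n$, and also for $i=n$ by periodicity. Thus $x'\in B_n(x,\eps)$.
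\end{proof}

\subsection{Proofs of Theorems B and A}

\begin{proof}[Proof of Theorem B]
Fix $f_0\in\cG$, and let $f=f_a$ with $a$ in the sets of full measure given by Theorem \ref{thm:D} and Proposition \ref{prop:sol}.

(1) This is Theorem \ref{thm:det}.

(2) By Propositions \ref{prop:local} and \ref{prop:crowd}, for each $\eta>0$ there are $O(e^{(h/2+3\eta)n})$ crowded points. Every other point of $\cW_n(\chi)$ lies on the orbit of a solitary point $x\in\cW_n(\chi)$. As $x$ is not a $\chi$-saddle, we have
$$\big(\lambda^+(x)\le\chi\text{ and }\lambda^-(x)\le0\big)\quad\text{or}\quad\big(\lambda^-(x)\ge-\chi\text{ and }\lambda^+(x)\ge0\big).$$
Together with (1), this gives $0<|\det(DF^n(x)-I)|\le4e^{\chi n}$, for $F=f$ in the first case and for $F=f^{-1}$ in the second. By Proposition \ref{prop:sol}, for large $n$ the set $\cW_n(\chi)$ has at most $8n\,e^{\chi n+10(\log n)^4}$ points that are not crowded. This proves (2) for $f$.

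It remains to check that the set $S\subset\cG$ where (1) or (2) fails is Haar null. For fixed $n$ and $C$, the condition that $\|(Df^n(x)-I)^{-1}\|<e^{Cn}$ on $\Fix(f^n)$ is open. Where it holds, $\#\cW_n(\chi)$ is upper semi-continuous in $f$. The entropy is upper semi-continuous on $\cG$ \cite{Ne}, and in (2) it suffices to consider rational $\chi$. So $S$ is Borel. It is invariant under conjugation, and we have shown that $\nu\{G:Gf_0\in S\}=0$ for every $f_0$. Hence
$$\nu(\phi S\psi)=\nu\{G:G\psi^{-1}\phi^{-1}\in S\}=0\qquad(\phi,\psi\in\cG).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $f$ satisfy the conclusions of Theorem B.

(1) For all $\eps,\eta>0$, the surface is covered by $O(e^{(h+\eta)n})$ Bowen balls $B_n(\cdot,\eps)$. By Proposition \ref{prop:local}, $P_n(f)$ is finite and is $O(e^{(h+3\eta)n})$. The reverse inequality in (\ref{Bowen}) is (I) if $h>0$, and is trivial if $h=0$.

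(2) Apply (III) with $\chi=h/2$. The points of $\Fix(f^n)$ that it does not count belong to $\cW_n(h/2)$. By Theorem B (2), their number is $O(e^{3hn/4})$.

(3) For each $\ell\ge1$ we have $\sum_{n:\,\ell\mid n}\ell e^{nh}z^n/n=-\log(1-e^{h\ell}z^\ell)$. So by (2), the product in the statement is the exponential of a power series with radius of convergence at least $e^{-h+\eta}$.
\end{proof}

\end{document}
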